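# Circular proofs can be made finitary: the Brotherston–Simpson conjecture for linear logic with fixed points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every circular proof in linear logic with least and greatest fixed points can be translated into a finite proof with explicit (co)induction. This settles the Brotherston–Simpson conjecture for μMALL. Cuts, alternating fixed points and splitting threads are unrestricted. The translation also applies to full linear logic and to intuitionistic logic, and it preserves computational content. In particular, every circular program over positive inductive and coinductive types is, at every type, extensionally equal to a program built from iterators and coiterators. The provability result extends to first-order fixed-point logics, with no assumption of arithmetic.

## 1. Introduction

A circular proof replaces induction rules by cycles that satisfy a global condition. The basic question about such proofs, due to Brotherston and Simpson [5], is whether they can do more than ordinary induction. Das [9] showed that circular and ordinary Gödel's T define the same functionals at all types, and proposed studying the extension to least and greatest fixed-point types. The standard calculi for these types are μMALL [1, 2] and μLJ [6, 7].

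### Previous results

- **First-order theories.** Cycles can be eliminated in the presence of arithmetic [4, 8, 21], or of explicit ordinals or well-founded relations [15, 22]. Without arithmetic, and with a fixed stock of inductive predicates, they cannot [3].
- **Programs.** Circular T is understood [9, 17]. For μLJ, Curzi and Das [7] proved that circular and finitary proofs represent the same *first-order functions on natural numbers*. Their proof passes through $\Pi^1_2\text{-}\mathsf{CA}_0$.
- **Linear logic.** Santocanale and Fortier [14, 20] solved the purely additive case. For μMALL, finitisation is known for fragments with stronger validity conditions, such as those of Doumane [11] and of Nollet, Saurin and Tasson [18]; see also [13]. To our knowledge the general case has remained open; see [10, 11, 18].

### Results

Write $\equiv$ for the usual categorical equality of finitary proofs, recalled in §2. Write μLL for μMALL with exponentials.

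**Theorem 1.** *Let $\Pi$ be a circular proof in μMALL, μLL or μLJ. To each vertex $v$ of the tree unfolding of $\Pi$ one can assign a finitary proof $d_v$ of the sequent at $v$, in the same logic, so that*
$$d_v\equiv r_v(d_{v_1},\dots,d_{v_k}),$$
*where $r_v$ is the rule at $v$ and $v_1,\dots,v_k$ are its premises.*

Thus the finitary proof at the root unfolds to $\Pi$ to any depth. Its construction is effective. The translation of finitary proofs into circular ones is known [11, 18], so we obtain:

**Corollary.** *Circular and finitary μMALL prove the same sequents.*

The equations in Theorem 1 determine the behaviour of programs.

**Theorem 2.** *Every circular μLJ program, of any type, is extensionally equal to a finitary μLJ program of that type. Here extensional equality is equality in the model of partial equivalence relations on untyped λ-terms.*

**Theorem 3.** *In linear, intuitionistic or classical first-order logic with equality and positive fixed points, over any set of axioms closed under substitution, every sequent with a circular proof has a finitary proof.*

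Theorem 3 is consistent with [3], because our invariants use new fixed-point formulas. All three theorems concern the standard thread condition; we do not treat bouncing threads.

### Method

Coinduction acts on one formula occurrence, with an invariant built from the rest of the sequent. This suffices when threads never split (§5).

To handle splitting, we replace a whole set of occurrences by one formula. Its connectives are those of a Maehara interpolant, and its fixed points are dictated by a deterministic parity automaton. The resulting proof has no splitting. It remains to show that the new formula implies the occurrences it replaces. After one coinduction, this implication has a circular proof in which fewer fixed-point variables take part in splitting, so we can argue by induction (§6).

Reduction to "thin" proofs by determinisation is inspired by Walukiewicz's completeness proof for the modal μ-calculus [24]. Strengthening a fixed point by its context goes back to Kozen [16]. Reading circular proofs as equations is due to Santocanale [20]. Proof-relevant interpolation is due to Čubrić and Saurin, and was extended to strongly valid circular proofs in [19].

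## 2. The calculi

Formulas of μMALL are built from literals and variables by $\otimes,⅋,1,\bot,\oplus,\&,0,\top,\mu,\nu$. Negation is De Morgan duality, with $X^\perp=X$ on variables. A sequent is a finite indexed family of closed formulas.

*Finitary proofs* use the rules of MALL, including cut and identity on all formulas, together with
$$\frac{\vdash\Gamma,F[\mu X.F/X]}{\vdash\Gamma,\mu X.F}\qquad\qquad \frac{\vdash\Gamma,I\qquad\vdash I^\perp,F[I/X]}{\vdash\Gamma,\nu X.F}.$$

A *circular proof* is a finite rooted graph of rule instances in which the second rule is replaced by unfolding of $\nu$. Every infinite path must carry a good thread. A *thread* is a sequence of occurrences that starts anywhere on the path and follows immediate ancestry. It is *good* if it is unfolded infinitely often and the least formula, in the subformula order, that it unfolds infinitely often is a $\nu$-formula.

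The calculus μLL adds $!$ and $?$ with their usual rules.

We present μLJ in one-sided form, using Lamarche's polarities. Each formula has weight $1$ (a type) or $0$ (a negated type, that is, a hypothesis). Negation exchanges the weights, and
$$w(\bot)=0,\qquad w(A⅋B)=w(A)+w(B),\qquad w(A\otimes B)=w(A)+w(B)-1.$$
Additives join formulas of equal weight and preserve it. A fixed point has the weight of its variable and of its body. Sequents have total weight $1$, and formulas of weight $0$ admit weakening and contraction. On types, $A^\perp⅋B$ is $A\to B$, the connective $\oplus$ is sum, and both $\otimes$ and $\&$ are product.

**Equality of proofs.** A *morphism* $A\to B$ is a finitary proof of $\vdash A^\perp,B$, and composition is cut. Let $\equiv$ be the least congruence that makes finitary proofs a categorical model [6, 12]. This means:

- They form a $*$-autonomous category with finite products (μMALL), a $*$-autonomous Seely category (μLL), or a bicartesian closed category (μLJ).
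- Open formulas act as functors, and $\mu$ and $\nu$ give initial algebras and final coalgebras.

From now on we write $=$ for $\equiv$. For $\eta\in\{\mu,\nu\}$ there is an isomorphism $\mathrm{fold}:F[\eta X.F/X]\to\eta X.F$, natural in the other variables of $F$. It interprets the unfolding rules.

We identify a sequent with the $⅋$ of its formulas, and suppress the associativity, symmetry and unit isomorphisms of $⅋$. An empty $⅋$ is $\bot$.

A reader interested only in provability may identify all proofs of the same sequent. Every equation below then holds trivially.

## 3. Two tools

### 3.1 A uniform shape for rules

A *modality* $M$ is one of the identity, $!$ (both unary), $\otimes$ or $\&$ (both binary). Put $M^+=M$, and let $M^-$ be its De Morgan dual. Each modality of arity $k$ has a derived rule
$$\mathsf K:\quad\frac{\vdash B_0^i,B_1^i,\dots,B_m^i\qquad(1\le i\le k)}{\vdash M^+(\vec B_0),M^-(\vec B_1),\dots,M^-(\vec B_m)}.$$
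For $\otimes$, use the tensor rule and then $⅋$-rules. For $\&$, use $\oplus$-rules and then the $\&$-rule. For $!$, use derelictions and then promotion.

The usual cut reductions give two laws, which say that $M$ is a symmetric lax monoidal functor.

- **(K1)** On two-formula sequents, $\mathsf K$ is the functorial action of $M^\pm$.
- **(K2)** Cutting $\mathsf K(\vec f)$ against $\mathsf K(\vec g)$ on $M(\vec B)$ gives $\mathsf K$ applied to the cuts of $f_i$ against $g_i$ on $B^i$.

Fix $M$. A *cell* of sign $\epsilon$ is a morphism $\beta:M^\epsilon(B^1,\dots,B^k)\to B$. A *map of cells* $\beta\to\beta'$, between cells of equal sign, is a morphism $u:B\to B'$ with *components* $u_i:B^i\to B'^i$ such that
$$u\circ\beta=\beta'\circ M^\epsilon(u_1,\dots,u_k).$$
Maps of cells compose.

Consider a nonempty family of cells $\beta_j$, at most one of them positive. Let $\epsilon$ be $+$ if one is positive, and $-$ otherwise. Applying $\mathsf K$ to identities gives
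$$\delta:M^\epsilon\big((⅋_jB_j^i)_i\big)\to ⅋_j\,M^{\epsilon_j}(\vec B_j).$$
The *merge* of the family is the cell $(⅋_j\beta_j)\circ\delta$.

The family is *full* if exactly one cell is positive. A full family defines an operation on proofs:
$$r(f_1,\dots,f_k)=(⅋_j\beta_j)\circ\mathsf K(f_1,\dots,f_k).$$

**Lemma 4.**

(a) *Merging in stages gives the same cell as merging at once. The $⅋$ of maps of cells is a map between the merges, with the $⅋$ of their components as components.*

(b) *If $u$ is a map between the merges of two full families, with operations $r$ and $r'$, then $u\circ r(\vec f)=r'(u_1\circ f_1,\dots,u_k\circ f_k)$.*

(c) *Let $\beta$ be an invertible cell, and take a family whose merge $\beta'$ has the sign of $\beta$. Adding the cell $(\beta^{-1})^\perp$ makes the family full. Its operation sends $c_1,\dots,c_k$ to a map $\beta\to\beta'$ with components $c_i$.*

*Proof.* By (K2), a composite of morphisms $\delta$ is again $\mathsf K$ applied to identities. By (K1) and (K2), both sides of a naturality square for $\delta$ equal $\mathsf K$ applied to the $⅋$ of the given morphisms. This proves (a).

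By (K2), merging part of a full family does not change its operation. For (b) we may therefore assume that both families are single cells, and then
$$u\circ\beta\circ\mathsf K(\vec f)=\beta'\circ M(\vec u)\circ\mathsf K(\vec f)=\beta'\circ\mathsf K\big((u_i\circ f_i)_i\big).$$
For (c), merge the given family first. By (K1) the result of the operation is $\beta'\circ M^\epsilon(\vec c)\circ\beta^{-1}$. ∎

### 3.2 Systems of equations

A *system* $S$ is a finite list of equations
$$X_1=_{\eta_1}F_{X_1},\quad\dots,\quad X_q=_{\eta_q}F_{X_q},\qquad \eta_j\in\{\mu,\nu\}.$$
Later variables are *higher*. A *term* is a formula whose free variables are among the $X_j$, and each $F_{X_j}$ is a term. A *valuation* $B$ assigns a closed formula to each variable; $t(B)$ is the resulting instance of a term $t$. Morphisms of valuations are taken componentwise.

Let $\theta_0$ be the identity substitution, and let $\theta_j$ be $\theta_{j-1}$ followed by
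$$[\,\eta_jX_j.(F_{X_j}\theta_{j-1})\,/\,X_j\,].$$
The *solution* of $S$ is the valuation $A=\theta_q$. Three facts follow directly from this definition.

- For $l\le j$, the formula $X_l\theta_j$ is a fixed point with unfolding $F_{X_l}\theta_j$. Its fold is natural in $X_{j+1},\dots,X_q$.
- *Truncate* $S$ by keeping the first $j$ equations and substituting closed formulas $\vec C$ for the other variables. The solution is then $\theta_j$ followed by $\vec C$. If $\vec C$ is taken from $A$, this solution agrees with $A$.
- The dual system $S^\perp$, which negates each right-hand side and exchanges $\mu$ and $\nu$, has solution $A^\perp$. Its folds are the morphisms $(\mathrm{fold}^{-1})^\perp$.

Let $X=X_j$ be a $\nu$-variable, and $(I_m)_{m\in R}$ a finite family of closed formulas. To *open $X$ with invariants $I_m$*, put
$$Z=A_X\oplus\bigoplus_{m\in R}I_m,$$
with injections $\mathrm{in}_0:A_X\to Z$ and $\mathrm{in}_m:I_m\to Z$.

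Let $\Theta(C)$ be the valuation obtained from $\theta_{j-1}$ by substituting $C$ for $X$, and the values in $A$ for the higher variables. It is functorial in $C$, and $\Theta(A_X)=A$. Put
$$A'=\Theta(Z),\qquad \iota=\Theta(\mathrm{in}_0):A\to A'.$$
Let $S'$ be the truncation of $S$ to the variables below $X$, with the other variables given their values in $A'$. Its solution agrees with $A'$.

**Lemma 5.** *For any morphisms $\gamma_m:I_m\to F_X(A')$ there is a morphism $h:A'\to A$ that commutes with the folds of the variables below $X$ and satisfies*
$$h\circ\iota=\mathrm{id},\qquad h_X\circ\mathrm{in}_m=\mathrm{fold}\circ F_X(h)\circ\gamma_m.$$

*Proof.* The formula $A_X$ is the final coalgebra of $G(C)=F_X(\Theta(C))$. Make $Z$ a $G$-coalgebra, using $G(\mathrm{in}_0)\circ\mathrm{fold}^{-1}$ on $A_X$ and $\gamma_m$ on $I_m$. Let $h_X:Z\to A_X$ be the coalgebra morphism, and put $h=\Theta(h_X)$.

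The second equation is the coalgebra law on $I_m$. The composite $h_X\circ\mathrm{in}_0$ is an endomorphism of a final coalgebra, hence the identity. This gives the first equation. Commutation with folds is their naturality. ∎

## 4. Schemes

The induction needs a class of circular arguments that is closed under our constructions.

**Definition.** A *scheme* has finitely many *nodes*, each with a finite set of *occurrences*. Each occurrence $o$ belongs to a system and has a term $t_o$ of that system. Different copies of a system count as different systems. The *value* of $o$ is $A_o=t_o(A)$, where $A$ is the solution of its system. The values at a node form its sequent.

A node is either a *leaf*, which carries a finitary proof of its sequent, or an *inner node*. An inner node $n$ carries the following data.

1. A modality $M$ of arity $k$, and nodes $n_1,\dots,n_k$ called its premises. The pairs $(n,i)$ are the *edges* of the scheme.
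2. One *active* occurrence. For a set $P$ of occurrences at $n$, put $M_P=M^+$ if $P$ contains the active occurrence, and $M_P=M^-$ otherwise.
3. A set of *marked* occurrences. The term of a marked occurrence is a variable $X$, and we say it is marked $X$. Put $t_o^+=F_X$ in that case, and $t_o^+=t_o$ if $o$ is unmarked.
4. For each edge $(n,i)$, a *parent* at $n$ for every occurrence at $n_i$. Each parent–child link is either *continuing* or *fresh*. Continuing links stay within one system.
5. For each occurrence $o$, a *coercion*, natural in the valuation $B$ of its system:
$$\kappa_o(B):M_o\big((t_{o^i}(B)\,⅋\,D_o^i)_i\big)\to t_o^+(B).$$

In item 5 and below, $P^i$ is the set of continuing children of $P$ along edge $i$, and $D_P^i$ is the $⅋$ of the values of its fresh children along that edge. We write $o$ for $\{o\}$, and $t_P$ and $A_P$ for the $⅋$ of the terms and of the values in $P$.

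The *cell* of $o$ is $\alpha_o=\kappa_o(A)$, followed by fold if $o$ is marked. Write $\alpha_P$ for the merge of the cells in $P$. The cells at $n$ form a full family, whose operation we call $r_n$.

A *thread* follows continuing links. It is *good* if it has infinitely many marks and the highest variable marked infinitely often is a $\nu$-variable. A scheme is *valid* if every infinite path has a good thread on some tail.

A system *branches* in a scheme if one of its occurrences has two continuing children along the same edge. A scheme is *thin* if no system branches.

Let $\mathrm{Sol}$ be the largest family of sets $\mathrm{Sol}(n)$ of finitary proofs of the sequent at $n$ such that:

- at a leaf, every element is the proof carried by that leaf;
- at an inner node, every element is $r_n(f_1,\dots,f_k)$ for some $f_i\in\mathrm{Sol}(n_i)$.

The largest family exists because these conditions are preserved by unions. A scheme is *solvable* if every $\mathrm{Sol}(n)$ is nonempty.

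**Proposition 6.** *A valid scheme in which at most one system branches is solvable.*

We prove this in §§5–6.

### Proof of Theorem 1 from Proposition 6

Rename apart the bound variables in the conclusion and cut formulas of $\Pi$. Form a system $S$ with one equation for each binder, listing inner binders before outer ones. The right-hand side for $X$ is the body of its binder, with maximal fixed-point subformulas replaced by their variables. By induction on $j$, the formula $X_j\theta_j$ is the subformula that binds $X_j$. Hence every conclusion or cut formula is $t(A)$ for a binder-free term $t$.

Propagate these terms towards the premises. Each rule keeps a term, passes to an immediate subterm, or replaces $X$ by $F_X$. Only finitely many terms arise, so finitely many decorated copies of each node suffice. Mark the occurrences that are unfolded.

Axioms become leaves. At other nodes the principal occurrence is active, and ancestry links are continuing. At a cut, add an active dummy occurrence of $\bot$, whose fresh children are the two cut formulas. Along an incoming edge, the dummy is a fresh child of the active occurrence. Since $\bot$ is the unit of $⅋$, dummies do not change the proofs of a sequent.

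The remaining data are as follows.

| Rule | $M$ | Active coercion | Other coercions |
|---|---|---|---|
| $⅋$, $\bot$, unfolding | identity | identity | identity |
| $\oplus$ | identity | $t_j\to t_1\oplus t_2$ | identity |
| weakening | identity | $\bot\to t$ | identity |
| contraction | identity | $t⅋t\to t$ | identity |
| dereliction | identity | $t\to{?t}$ | identity |
| $\&$ | $\&$ | identity | $t\oplus t\to t$ |
| $\otimes$ | $\otimes$ | identity | $t⅋\bot\cong t$ |
| cut | $\otimes$ | $C\otimes C^\perp\to\bot$ | $t⅋\bot\cong t$ |
| promotion | $!$ | identity | ${??t}\to{?t}$ |

These coercions are natural, and in each row $r_n$ is the original rule up to cut reduction.

The two notions of good thread agree. Suppose $X_j$ is the highest variable marked infinitely often on a thread, and consider a tail with no higher marks. After one mark $X_j$ and until the next, the set of free variables of $t\theta_{j-1}$ can only shrink, and it ends as $\{X_j\}$. So $X_j$ is free in all these formulas. Thus $A_{X_j}$ is a subformula of every value on the tail, and is the least formula unfolded infinitely often.

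The scheme is therefore valid, and only $S$ can branch. Choose an element of $\mathrm{Sol}$ at the root, and then recursively choose witnesses at the premises. These are the proofs $d_v$. ∎

### Opening a variable in a scheme

Suppose $X$ has been opened in $S$. To *move* an $S$-occurrence to $S'$, substitute the values in $A'$ for $X$ and all higher variables, in its term and coercion.

Let $o$ be an $S$-occurrence at an inner node, not marked with a variable above $X$. Its *opened cell* $\alpha'_o$ is $\kappa_o(A')$, followed by fold if $o$ is marked with a variable below $X$. If $o$ is not marked $X$, this is its cell after it is moved.

Let $h$ be as in Lemma 5, and write $h_P=t_P(h)$. Naturality of coercions and folds gives:

> **(∗)** There is a map of cells $\alpha'_o\to\alpha_o$ with components $h_{o^i}⅋\mathrm{id}$. It is $\mathrm{fold}\circ F_X(h)$ if $o$ is marked $X$, and $h_o$ otherwise.

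## 5. Thin schemes

This step is close to the known finitisation arguments [11, 14, 18].

**Lemma 7.** *Every valid thin scheme is solvable.*

*Proof.* Call a scheme *slotted* if its occurrences are numbered, injectively at each node, so that continuing links preserve numbers.

We may assume that the scheme is slotted. Indeed, let $N$ bound the number of occurrences at a node, and take a copy of each node for each injection of its occurrences into $\{1,\dots,N\}$. Along an edge, give continuing children the numbers of their parents, which is injective by thinness. Give the other children unused numbers. The new scheme is valid, and its solvability implies that of the old one.

We show that a valid slotted scheme has a *strict solution*: one proof $f_n$ per node, equal to the given proof at leaves, with $f_n=r_n(f_{n_1},\dots,f_{n_k})$ at inner nodes. We use induction on the number of inner nodes. If there are none, there is nothing to prove.

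Suppose the inner nodes are not strongly connected. Then some nonempty proper set $C$ of them has all its premises in $C$ or among the leaves. Solve $C$ together with the leaves by induction. Turn the nodes of $C$ into leaves carrying these proofs, and apply induction again.

If there is one inner node and it has no loop, apply its operation to the proofs at its premises.

In the remaining case, some infinite path traverses every edge between inner nodes infinitely often. Its good thread has a constant number. So it selects one occurrence $o_n$ at each inner node $n$, and $o_{n_i}$ is the continuing child of $o_n$ along every edge between inner nodes. These occurrences belong to one system $S$, and the highest variable $X$ that marks any of them is a $\nu$-variable.

Let $R$ be the set of nodes $n$ at which $o_n$ is marked $X$. Open $X$ with invariants
$$I_n=\big(⅋_{o\ne o_n}A_o\big)^\perp\qquad(n\in R),$$
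where $o$ ranges over the occurrences at $n$. Modify the scheme as follows.

- Move every $o_n$ to $S'$.
- Give each edge into a leaf its own copy of that leaf. If the copy contains a continuing child of $o_n$, move that child to $S'$ and compose the leaf's proof with $\iota$ at that child.
- Turn each $n\in R$ into a leaf carrying $\mathrm{in}_n:I_n\to A'_X$.

No fresh child has changed its value. The new scheme is slotted and has fewer inner nodes. It is valid, because its infinite paths avoid $R$ and keep their good threads. Let $(g_n)$ be a strict solution.

For $n\in R$, take the cells of the old node with $\alpha'_{o_n}$ in place of $\alpha_{o_n}$. Applying their operation to the $g_{n_i}$ gives a morphism $\gamma_n:I_n\to F_X(A')$. Let $h$ be given by Lemma 5. Define $f_n$ by composing $g_n$ with $h$ at the moved occurrence, if there is one.

At copies of old leaves this restores the original proof, since $h\circ\iota=\mathrm{id}$. At inner nodes outside $R$, the required equation follows from (∗) and Lemma 4(a,b). At $n\in R$,
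$$f_n=h_X\circ\mathrm{in}_n=\mathrm{fold}\circ F_X(h)\circ\gamma_n=r_n(f_{n_1},\dots,f_{n_k}),$$
where the last step again uses (∗) and Lemma 4(a,b). ∎

## 6. Removing branching

We prove Proposition 6. Let $\Sigma$ be a valid scheme in which no system other than $S$ branches. We use induction on the number of variables of $S$, over all such schemes. The other systems may have any size.

**No variables.** All terms of $S$ are closed, and no $S$-thread is good. Declare all links between $S$-occurrences fresh. This preserves the operations and validity, and makes the scheme thin. Apply Lemma 7.

**The highest variable $X$ is a $\mu$-variable.** Truncate $S$ by substituting $A_X$ for $X$. Unmark each occurrence marked $X$, declare all its children fresh, and use its old cell as its coercion. Values and operations are unchanged. A good thread is marked $X$ only finitely often, so one of its tails remains a good thread. The induction hypothesis applies.

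For the rest of this section, **the highest variable $X$ is a $\nu$-variable.**

### 6.1 Deterministic interpolants

A *block* is a set $P$ of $S$-occurrences at a specified node $n$. Let $L(P)$ be the set of infinite paths from $n$ that carry a good thread starting in $P$. Goodness depends only on tails, so
$$(n,i)\,\pi\in L(P)\iff\pi\in L(P^i).\tag{1}$$

A nondeterministic parity automaton recognises $L(P)$ by guessing the thread. Every ω-regular language has a deterministic parity automaton (McNaughton's theorem, in parity form [23]). Take one for each $L(P)$, let it also record the current block, and keep the states reachable along paths. Form the disjoint union of these automata.

This gives a finite set of *states*. Each state $s$ has a block $P_s$, and every block is the block of some state. If $P_s$ is at an inner node, then $s$ has successors $s\cdot i$ with blocks $P_s^i$. Order the states linearly by priority, breaking ties arbitrarily. Label a state $\nu$ if its priority is even, and $\mu$ otherwise. By (1), for every state $s$ and infinite path $\pi$ from its node:

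> **(†)** $\pi\in L(P_s)$ if and only if the highest state occurring infinitely often in the run from $s$ along $\pi$ is labelled $\nu$.

For each $S$-occurrence $o$, fix a state $s(o)$ with block $\{o\}$.

Call $s$ *terminal* if $P_s$ is empty or is at a leaf. For terminal $s$, let $y_s$ be the closed formula $A_{P_s}$. Otherwise let $y_s$ be a new variable. Define a system $T$, with the order and labels of the states, by the equations
$$y_s=M_{P_s}\big((y_{s\cdot i}\,⅋\,D^i_{P_s})_i\big)\qquad(s\text{ not terminal}).\tag{2}$$
Let $V_s$ be the value of $y_s$. For nonterminal $s$, the fold of (2) is an invertible cell, which we call $\beta_s$.

**Lemma 8.** *There are nonempty sets $E_s$ of morphisms $V_s\to A_{P_s}$ with the following properties. If $s$ is terminal, then $E_s=\{\mathrm{id}\}$. Otherwise every $e\in E_s$ is a map of cells $\beta_s\to\alpha_{P_s}$ with components $e_i⅋\mathrm{id}$, where $e_i\in E_{s\cdot i}$.*

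### 6.2 Proof of Lemma 8

Let $R$ be the set of $S$-occurrences marked $X$. Open $X$ with invariants $I_o=V_{s(o)}$ for $o\in R$. This gives $S'$, $A'$, $\iota$ and the injections $\mathrm{in}_o$. We construct a scheme $\Sigma^\sharp$.

**Main nodes.** These are the tuples $(s;U;s_1,\dots,s_m)$ such that
$$P_s=U\sqcup P_{s_1}\sqcup\dots\sqcup P_{s_m}$$
and every $P_{s_j}$ is nonempty. There are finitely many. The sequent of such a node is
$$\vdash V_s^\perp,\ (t_o(A'))_{o\in U},\ V_{s_1},\dots,V_{s_m}.$$
The first occurrence has term $y_s^\perp$ in $T^\perp$. The elements of $U$ are moved to $S'$. The remaining occurrences have terms $y_{s_j}$ in $T$.

If $s$ is terminal, so is every $s_j$. The node is then a leaf carrying $t_U(\iota)⅋\mathrm{id}$.

Otherwise the node has the modality of the underlying node of $\Sigma$. If the active occurrence of that node lies in $U$ or in some $P_{s_j}$, the corresponding occurrence is active. If it lies outside $P_s$, the occurrence $y_s^\perp$ is active.

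Define the *$i$-th successor* of the node to be the main node
$$\big(s\cdot i;\ (U\setminus R)^i;\ (s_j\cdot i)_j,\ (s(o)\cdot i)_{o\in U\cap R}\big).\tag{3}$$
States with empty blocks are omitted from the final list, and the corresponding occurrences are omitted below. Their value is $\bot$, so this does not affect the coercions.

The $i$-th premise is an *intermediate node*, which consists of the following children. A *constant* means an occurrence in the empty system.

| Occurrence | Children along edge $i$ | Coercion |
|---|---|---|
| $y_s^\perp$, marked | $y_{s\cdot i}^\perp\otimes(D^i_{P_s})^\perp$, continuing | identity |
| $y_{s_j}$, marked | $y_{s_j\cdot i}$, continuing; the constant $D^i_{P_{s_j}}$, fresh | identity |
| $o\in U\setminus R$, marked as in $\Sigma$ | the elements of $o^i$ in $S'$, continuing; the constant $D_o^i$, fresh | $\kappa_o$, moved to $S'$ |
| $o\in U\cap R$, unmarked | $y_{s(o)\cdot i}$ in $T$ and the constant $D_o^i$, both fresh | $\mathrm{in}_o\circ\beta_{s(o)}$ |

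**Intermediate nodes.** Each is an unmarked $\otimes$-rule on $y_{s\cdot i}^\perp\otimes(D^i_{P_s})^\perp$, treated as in §4. Its left premise is the main node (3), reached by continuing links. Its right premise, reached by fresh links, consists of $(D^i_{P_s})^\perp$ and the constants. The $⅋$ of these constants is $D^i_{P_s}$, and we make this premise a leaf carrying the identity. Thus the intermediate node sends a proof $c$ of (3) to $c⅋\mathrm{id}$.

**Validity.** An infinite path in $\Sigma^\sharp$ alternates between main and intermediate nodes. We may assume that it starts at a main node $(s;U;\vec s)$. It projects to a path $\pi$ in $\Sigma$.

If $\pi\notin L(P_s)$, the $T^\perp$-thread is good by (†). Otherwise there is a good thread $\tau$ along $\pi$ starting in $P_s$, and there are two cases.

- If $\tau$ always stays in the $U$-component, it never meets $R$, by (3). It then gives a good $S'$-thread.
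- Otherwise $\tau$ at some point lies in the block of a $T$-occurrence. The successors of that block are never empty, and the $T$-thread from that occurrence is good by (†).

So $\Sigma^\sharp$ is valid. Only $S'$ can branch in it, and $S'$ has fewer variables than $S$. **By the induction hypothesis, $\Sigma^\sharp$ is solvable.** Write $\mathrm{Sol}^\sharp$ for its solution sets.

**The coinduction.** For each $o\in R$ and each $i$, choose
$$c_{o,i}\in\mathrm{Sol}^\sharp(s(o)\cdot i;\ o^i;\ \varnothing),\qquad c_{o,i}:V_{s(o)\cdot i}\to t_{o^i}(A').$$
Put
$$\gamma_o=\alpha'_o\circ M_o\big((c_{o,i}⅋\mathrm{id})_i\big)\circ\beta_{s(o)}^{-1}:\ I_o\to F_X(A'),$$
and let $h:A'\to A$ be given by Lemma 5. That lemma and (∗) yield
$$h_X\circ(\mathrm{in}_o\circ\beta_{s(o)})=\alpha_o\circ M_o\big(((h_{o^i}\circ c_{o,i})⅋\mathrm{id})_i\big).\tag{4}$$

**The sets $E_s$.** Let $(E_s)$ be the least family closed under the following rule: if $c\in\mathrm{Sol}^\sharp(s;U;s_1,\dots,s_m)$ and $e_j\in E_{s_j}$ for all $j$, then
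$$e=(h_U⅋e_1⅋\cdots⅋e_m)\circ c\ \in E_s.\tag{5}$$
The case $m=0$ shows that every $E_s$ is nonempty, and that $h_{o^i}\circ c_{o,i}\in E_{s(o)\cdot i}$.

We verify the required properties by induction on the generation of $e$. If $s$ is terminal, then $c=t_U(\iota)⅋\mathrm{id}$ and all $e_j$ are identities. So $e=\mathrm{id}$, because $h\circ\iota=\mathrm{id}$.

Let $s$ be nonterminal, and let $\beta$ be the merge of all cells at the main node except that of $y_s^\perp$. By Lemma 4(c), $c$ is a map $\beta_s\to\beta$ with components $c_i⅋\mathrm{id}$, where $c_i$ lies in $\mathrm{Sol}^\sharp$ at the successor (3). Each factor of $h_U⅋e_1⅋\cdots⅋e_m$ is also a map of cells:

- For $o\in U\setminus R$, by (∗), $h_o$ is a map $\alpha'_o\to\alpha_o$ with components $h_{o^i}⅋\mathrm{id}$.
- For $o\in U\cap R$, by (4), $h_o=h_X$ is a map $\mathrm{in}_o\circ\beta_{s(o)}\to\alpha_o$ with components $(h_{o^i}\circ c_{o,i})⅋\mathrm{id}$.
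- By induction, $e_j$ is a map $\beta_{s_j}\to\alpha_{P_{s_j}}$ with components $e_{j,i}⅋\mathrm{id}$, where $e_{j,i}\in E_{s_j\cdot i}$.

By Lemma 4(a), $e$ is a map $\beta_s\to\alpha_{P_s}$. Its $i$-th component is $e'_i⅋\mathrm{id}$, where
$$e'_i=\Big(h_{(U\setminus R)^i}\ ⅋\ \big(⅋_j\,e_{j,i}\big)\ ⅋\ \big(⅋_{o\in U\cap R}\,h_{o^i}\circ c_{o,i}\big)\Big)\circ c_i.$$
Factors belonging to empty blocks are $\mathrm{id}_\bot$ and can be dropped. What remains is an instance of (5) at the node (3). Hence $e'_i\in E_{s\cdot i}$. ∎

### 6.3 Solving $\Sigma$

Fix an element $e_o\in E_{s(o)}$ for every $S$-occurrence $o$. We construct a thin scheme $\Sigma^\flat$.

Its nodes are the tuples $(n;s_1,\dots,s_m)$ in which the blocks $P_{s_j}$ are nonempty and partition the $S$-occurrences at $n$. Each block is replaced by one $T$-occurrence with term $y_{s_j}$. The other occurrences of $n$ are kept. If $n$ is a leaf, then $V_{s_j}=A_{P_{s_j}}$, and the new node carries the same proof.

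If $n$ is inner, keep its modality, and let the occurrence that represents the old active occurrence be active. Mark each $y_{s_j}$. Along edge $i$, give it the continuing child $y_{s_j\cdot i}$, omitted if its block is empty, and the fresh children of $P_{s_j}$. By (2), its coercion can be the identity. Occurrences outside $S$ keep their marks, children and coercions.

Finally, replace every fresh child $o$ that belongs to $S$ by a fresh $T$-occurrence $y_{s(o)}$. Precompose its parent's coercion with $e_o:V_{s(o)}\to A_o$ at that position. The children along edge $i$ now form a node of $\Sigma^\flat$ over $n_i$.

No system branches in $\Sigma^\flat$. To see that it is valid, project an infinite path to $\Sigma$ and take a good thread. If the thread is outside $S$, it is still present. If it is in $S$, it starts in one of the blocks, and the $T$-thread of that block is good by (†). By Lemma 7, $\Sigma^\flat$ is solvable. Write $\mathrm{Sol}^\flat$ for its solution sets.

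Let $W(n)$ be the set of all proofs
$$(\mathrm{id}⅋e_1⅋\cdots⅋e_m)\circ g,\qquad g\in\mathrm{Sol}^\flat(n;s_1,\dots,s_m),\quad e_j\in E_{s_j},$$
over all nodes of $\Sigma^\flat$ above $n$. Every $W(n)$ is nonempty. At a leaf it contains only the given proof.

At an inner node, Lemmas 8 and 4(a) show that $\mathrm{id}⅋e_1⅋\cdots⅋e_m$ is a map from the merge of the cells in $\Sigma^\flat$ to the merge of those in $\Sigma$. Its $i$-th component is the $⅋$ of identities on occurrences outside $S$, elements of $E_{s_j\cdot i}$ on the continuing blocks, and the morphisms $e_o$ on the fresh blocks. By Lemma 4(b), every element of $W(n)$ is therefore $r_n(f_1,\dots,f_k)$ with $f_i\in W(n_i)$.

Thus $W(n)\subseteq\mathrm{Sol}(n)$ for all $n$, and $\Sigma$ is solvable.

**Weights.** For μLJ we must also check that the constructions respect weights. Every $⅋$ we formed is over part of a sequent, so it has weight $0$ or $1$. The weight of a merge is the sum of the weights of its cells. For $\otimes$ and $⅋$ this follows from the weight formulas. For $\&$ and $\oplus$ it holds because each cell has the same weight in both premises.

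Give $y_s$ the weight of $A_{P_s}$. Then (2) respects weights, each invariant has the weight of the opened variable, and each sequent constructed has total weight $1$.

This completes the proof of Proposition 6, and hence of Theorem 1. ∎

## 7. Programs of all types

Interpret types as partial equivalence relations (PERs) on untyped λ-terms modulo β. Interpret $\to,\times,+$ as usual, and $\mu,\nu$ as least and greatest fixed points under inclusion.

Each rule is realised by a λ-term, and the unfolding rules by the identity. Iteration and coiteration are realised by the recursive definitions $g=a\circ F(g)$ and $g=F(g)\circ c$. Induction on ordinal approximants shows that these give the unique algebra and coalgebra morphisms. So this well-known interpretation is a categorical model, and $\equiv$-equal proofs have related realisers.

The programs $p_v$ of a circular proof are obtained by solving its finitely many equations $p_v=r_v(p_{v_1},\dots,p_{v_k})$ with a fixed-point combinator.

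*Proof of Theorem 2.* Take the proofs $d_v$ of Theorem 1, and the system $S$ and terms of §4. We show that $p_v$ and $d_v$ are related, by the standard signature argument of Streett and Emerson.

Order PERs by inclusion at weight $1$ and by reverse inclusion at weight $0$. All terms are then monotone. Let $\lambda$ be an ordinal at which all monotone iterations on PERs have converged. A *signature* $\sigma$ assigns an ordinal $\sigma_j\le\lambda$ to each $\nu$-variable $X_j$.

A signature determines a valuation $A^\sigma$ in PERs, from the highest variable downwards. Let $G_j$ be $F_{X_j}\theta_{j-1}$ as a function of $X_j$, with the higher variables interpreted by $A^\sigma$. If $X_j$ is a $\mu$-variable, $A^\sigma_{X_j}$ is the least fixed point of $G_j$. Otherwise it is $G_j^{\sigma_j}$, where
$$G_j^{\xi}=\bigwedge_{\zeta<\xi}G_j(G_j^\zeta).$$
We have $A^\sigma\ge A$, with equality when all entries of $\sigma$ are $\lambda$.

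Give each occurrence at a vertex $v$ a signature, and interpret its term accordingly. Call $v$ *correct* for these signatures if $p_v$ and $d_v$ send related inputs to related outputs. Input PERs have only shrunk and the output PER has only grown. So correctness does not depend on the realiser chosen for $d_v$, and we may use $r_v(d_{v_1},\dots,d_{v_k})$. For the same reason, axioms are always correct.

Suppose the root is incorrect when all entries are $\lambda$. From any incorrect vertex we can pass to an incorrect premise, as follows.

- At a rule other than unfolding, ancestors inherit their signatures, and cut formulas get the constant signature $\lambda$. The rule is sound for arbitrary PERs, so some premise is incorrect.
- At an unfolding of a $\mu$-variable $X_j$, reset the entries below $j$ of that occurrence to $\lambda$. Its PER is unchanged.
- At an unfolding of a $\nu$-variable $X_j$, note that correctness is preserved by meets of chains in any one position. These are intersections at the output and unions at an input. So the premise is incorrect when that occurrence is interpreted by $G_j(G_j^\zeta)$, for some $\zeta<\sigma_j$. Replace $\sigma_j$ by $\zeta$ and reset the lower entries to $\lambda$.

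This produces an infinite branch. Take a good thread on it, and let $X_j$ be the highest variable that it unfolds infinitely often. From some point on, the $j$-th entry along this thread never increases, and it decreases infinitely often. This is impossible, so the root is correct. ∎

## 8. First-order logic

Add individual terms, atomic predicates, quantifiers, and equality $a=b$ with dual $a\ne b$. Fixed points now have the form $(\eta X\vec z.F)(\vec a)$, where $\vec z$ includes all free individual variables of $F$. Add the usual quantifier rules, substitution, the axiom $\vdash a=a$, and the rule
$$\frac{\vdash\Gamma[a/x,b/y]}{\vdash\Gamma[b/x,a/y],\ a\ne b}.$$

Finitary coinduction uses a predicate $I(\vec z)$ as invariant. Goodness of threads refers to the operators $\eta X\vec z.F$ that are unfolded. Classical logic has weakening and contraction for all formulas. In intuitionistic logic, equalities have weight $1$ and quantifiers preserve weight.

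*Proof of Theorem 3.* Identify all proofs of the same sequent, so that every equation in §§3–6 is trivial. Read "closed" as "without free predicate variables". Valuations assign predicates with no free individual variables, and their morphisms are provable implications. Non-logical axioms become leaves. The argument then needs three changes.

**New modalities.** Add three unary modalities:

- $\forall y(-)$, with dual $\exists y(-)$;
- substitution of individual terms, which is self-dual;
- $(a\ne b)⅋(-)$, with dual $(a=b)\otimes(-)$.

Rule $\mathsf K$ is immediate for the first two. For the third, tensor each $B_j$ with $a=a$ for $j\ge1$, and apply the equality rule.

The $\forall$-rule uses the first modality. Its context coercions $\exists y\,t\to t$ exist by the eigenvariable condition. The substitution rule uses the second, with identity coercions and a dummy active occurrence. The equality rule uses the third, with context coercions
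$$(a=b)\otimes t[a/x,b/y]\to t[b/x,a/y].$$
The $\exists$-rule uses the identity modality and the coercion $t[a/y]\to\exists y\,t$.

Each formula of $\Pi$ still has only finitely many decorations by terms, since a decoration only chooses variables of $S$ for its maximal fixed-point operators.

**Opening.** A marked occurrence now has a term $X(\vec a)$, and its $t^+$ is $F_X(\vec a)$. So each invariant $I_m$ comes with the argument tuple $\vec a_m$ of its marked occurrence. Use the predicate
$$Z(\vec z)=A_X(\vec z)\oplus\bigoplus_m\exists\vec x\,\big((\vec z=\vec a_m)\otimes I_m\big),$$
where $\vec x$ lists the free variables of the $I_m$ and $\vec a_m$, and $\vec z$ is fresh.

Then $I_m\to Z(\vec a_m)$ is provable, and serves as $\mathrm{in}_m$. Given proofs of $I_m\to F_X(A')(\vec a_m)$, the equality and quantifier rules give $Z(\vec z)\to F_X(A')(\vec z)$; the summand $A_X$ is treated as before. Coinduction and monotonicity then give $h:A'\to A$. This is Lemma 5.

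**Interpolants.** For nonterminal $s$, let $y_s$ be $Y_s(\vec x)$, where $Y_s$ is a new predicate variable and $\vec x$ lists the finitely many individual variables in the terms and modalities of $\Sigma$. Then (2) is a system of predicate equations.

With these changes, the constructions and validity arguments of §§4–6 apply verbatim. ∎
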